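\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Existence and smoothness of the density of states\\
for Poisson Schr\"odinger operators\\ by an interpolation argument}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bally and Caramellino \cite{BC} deduce the regularity of a measure from a balance between the accuracy of a family of approximations and the growth of their norms. We apply this idea to the Schr\"odinger operator with a repulsive Poisson potential. Only the positions of the impurities are random, so Wegner's argument is not available. We prove that the integrated density of states is absolutely continuous in every dimension, for every intensity and at all energies. The single site potential may be either non increasing along rays, which includes hard obstacles and long range tails, or isotropic with compact support. For smooth, compactly supported potentials of the first kind, the density is $C^\infty$ near the bottom of the spectrum in every dimension, and everywhere in dimension one. More generally, it is smooth at all positive energies where the transport exponent is smaller than $2/d$.
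\end{abstract}

\parindent 0pt
\parskip 3pt

\section{Introduction}

We study the regularity of the density of states of the random operator
\begin{equation}\label{H}
H=-\Delta+V_\omega,\qquad V_\omega(x)=\sum_{y\in\omega}u(x-y),
\end{equation}
on $L^2(\R^d)$, where $\omega$ is a Poisson point process of intensity $\rho>0$ and $u\geq0$ is a fixed profile. This is the basic model of an amorphous medium. Its integrated density of states $N(E)$ is the number of states per unit volume with energy at most $E$. The asymptotics of $N$ at the bottom of the spectrum were found by Donsker and Varadhan \cite{DV} and Nakao \cite{Na}. Localization was proved by Stolz \cite{St} for $d=1$, and by Germinet, Hislop and Klein \cite{GHK} at low energies for every $d$. But for $d\geq2$ it has remained open, to our knowledge, whether $N$ has a density, even in the localized regime. We refer to \cite{KM}, \cite{LMW} and \cite{PF} for surveys.

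The difficulty is that (\ref{H}) contains no random coupling constants. When such constants are present and have a bounded density, one averages over them and obtains Wegner's estimate \cite{We}. See \cite{CHK} for alloy type models and \cite{CH} for a Poisson model with additional random couplings. Smoothness of the density for Anderson models (\cite{ST}, \cite{BCKP}, \cite{DKM}) also relies on the regularity of the couplings. Moving an impurity, on the other hand, raises the potential in some places and lowers it in others. The general tools which avoid averaging give a logarithmic modulus of continuity: see \cite{BK} for bounded potentials in dimension $d\leq3$, and \cite{GK2} for the localized regime.

Our approach comes from probability. Fournier and Printems \cite{FP}, Debussche and Romito \cite{DR} and Bally and Caramellino \cite{BC} obtain the regularity of a law from integration by parts formulas for approximating laws. The weights in these formulas may blow up, as long as the approximations converge fast enough. In \cite{BC} this is expressed as an interpolation inequality in Orlicz and Sobolev spaces. We use the same principle for the measure $\nu=dN$, and we obtain two results.

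The first one is the existence of the density (Theorem \ref{ThAC}). If $u$ is non increasing along rays, or if $u$ is compactly supported and isotropic near the edge of its support, then
\[
\nu(dE)=n(E)\,dE\quad\mbox{on the whole real line.}
\]
For compactly supported profiles of the first kind, $n$ belongs locally to an exponential Orlicz space on $(0,\infty)$, and
\[
N(E+\varepsilon)-N(E)\leq C\varepsilon\ln^d(1/\varepsilon).
\]
Here the balance concerns the effect of adding an impurity. We replace this effect by a perturbation of rank $k$. This gives a density of size $k$, and an error in total variation of size $\exp(-ck^{1/d})$.

The second result is smoothness (Theorems \ref{ThCrit} and \ref{ThSmooth}). Let $u\in C_c^\infty(\R^d)$ be non increasing along rays. Then
\[
n\in C^\infty(\R)\ \mbox{ if }d=1,\qquad n\in C^\infty(-\infty,E_0)\ \mbox{ for every }d,
\]
where $E_0>0$ tends to infinity with $\rho$. The proof goes as follows. If one dilates a box of side $L$ together with the impurities, then all the eigenvalues decrease. Integration by parts along this dilation shows that a finite volume approximation $\nu_L$ of $\nu$ is smooth on the scale $L^{-d/2}$. The estimate blows up as $L\to\infty$, because Poisson processes with different intensities are mutually singular. But if a wave packet travels no farther than $t^\beta$ in time $t$, then $\nu$ and $\nu_L$ agree at frequency $t$ as soon as $L\gg t^\beta$. The balance is favourable when $\beta<2/d$.

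Several ingredients have been used before. Sznitman \cite{Sz} uses small dilations of a Poisson cloud in order to prove deconcentration of the principal eigenvalue among hard obstacles. Averaging along a non linear monotone family of operators is due to Combes, Hislop and Mourre \cite{CHM}. Klopp, Loss, Nakamura and Stolz \cite{KLNS} obtain a Wegner estimate at low energies for the random displacement model by moving the impurities in suitable directions. The spectral shift estimate which we need is essentially that of \cite{HKNSV}, and our multiscale analysis follows \cite{Sp} and \cite{GK1}.

Section \ref{sect-crit} contains the balance criteria and the precise statements. We prove existence of the density in Section \ref{sect-ex} and smoothness in Section \ref{sect-smooth}. The spectral shift estimate is proved in Appendix \ref{app-ssf} and the multiscale estimate in Appendix \ref{app-msa}.

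\section{Criteria for the regularity of the density of states}\label{sect-crit}

\subsection{Notations}

We set $\Lambda_L=(-L/2,L/2)^d$ and $\chi=1_{\Lambda_1}$, and $B(x,r)$ is the open ball. For a cube $Q$, $H_Q$ is the restriction of $H$ to $Q$ with Dirichlet boundary conditions, and $H_L=H_{\Lambda_L}$. We write $H_L(\omega)$, $\E_\rho$ or $\nu_\rho$ when the configuration or the intensity has to be specified. The constants $c,C>0$ may change from line to line.

If $u\geq0$ is bounded and has compact support, the density of states measure is given by
\begin{equation}\label{dos}
\nu(f)=\E\tr(\chi f(H)\chi)=\lim_{L\to\infty}L^{-d}\,\E\tr f(H_L),\qquad f\in C_c(\R).
\end{equation}
It is carried by $[0,\infty)$, and its Laplace transform is
\begin{equation}\label{Laplace}
\int e^{-tE}\nu(dE)=(4\pi t)^{-d/2}\,\mathbf{E}\exp\Big(-\rho\int\big(1-e^{-\int_0^tu(b_s-y)ds}\big)dy\Big),
\end{equation}
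where $b$ is the Brownian bridge from $0$ to $0$ associated with $\Delta$ (see \cite{PF}). For a general Borel function $u:\R^d\to[0,\infty]$ we define $\nu$ by (\ref{Laplace}), that is, as the vague limit of the measures associated with $(u\wedge j)1_{B(0,j)}$. We put $N(E)=\nu((-\infty,E])$.

We use the following standard facts about $-\Delta+V$, with $V\geq0$ locally bounded, on $\R^d$ or on a cube. The constants do not depend on $V$.

By the Feynman--Kac formula, the heat kernel is bounded by the free one. Next, let $\theta$ be a smooth cut-off function and suppose that $(-\Delta+V-z)\varphi=0$ in the $\frac12$-neighbourhood $S$ of $\supp\nabla\theta$. Then Caccioppoli's inequality gives
\begin{equation}\label{Cacc}
\|[\Delta,\theta]\varphi\|\leq C\|1_S\varphi\|,
\end{equation}
where $C$ depends on $\|\theta\|_{C^2}$ and on an upper bound for $\mathrm{Re}\,z$. Finally, for two sets $S,S'$ at distance $r$ one has the Combes--Thomas estimates \cite{CT}:
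\begin{align}
\|1_S(H-E-i\eta)^{-1}1_{S'}\|&\leq C\eta^{-1}e^{-c\eta r}&&\mbox{for $E$ bounded, }0<\eta\leq1,\label{CT1}\\
\|1_S(H_Q-z)^{-1}1_{S'}\|&\leq 2\mu^{-1}e^{-r\sqrt{\mu/2}}&&\mbox{if }H_Q\geq\mathrm{Re}\,z+\mu,\ \mu>0.\label{CT2}
\end{align}

\subsection{Two balance criteria}

The next two lemmas are elementary one dimensional versions of the criteria in \cite{BC} and \cite{FP}. In both of them $J$ is a bounded open interval and $\mu$ is a finite positive measure on $J$.

\begin{lemma}\label{Bal1}
Let $p\geq1$ and $\varepsilon_k\to0$. Suppose that for every large integer $k$ and every $f\in C_c^\infty(J)$ with $0\leq f\leq1$,
\begin{equation}\label{bal1}
\mu(f)^p\leq C(k\|f\|_1+\varepsilon_k).
\end{equation}
Then $\mu$ has a density $n$. If $p=1$ and $\varepsilon_k=\exp(-ck^{1/d})$, then $\int_J\exp(c'n^{1/d})<\infty$ for some $c'>0$, and $\mu(Z)\leq C'|Z|\ln^d(2+1/|Z|)$ for every Borel set $Z\subset J$.
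\end{lemma}

\textbf{Proof}. By monotone convergence and outer regularity, (\ref{bal1}) holds for $f=1_Z$. If $|Z|=0$, we let $k\to\infty$ and get $\mu(Z)=0$. Now let $p=1$. For $Z=\{n>2Ck\}$ we obtain $2Ck|Z|\leq Ck|Z|+C\varepsilon_k$, so $|Z|\leq\varepsilon_k$. This gives the exponential integrability. For the last inequality we take $k$ equal to a large multiple of $\ln^d(2+1/|Z|)$. $\square$

\begin{lemma}\label{Bal2}
Let $\mu_L$, for $L$ large, be positive measures on $J$ with bounded total mass. Let $a,b,\gamma>0$ satisfy $a\gamma<1$, and assume the following.

$i)$ For every large $m$, the distributional derivative $\mu_L^{(m)}$ is a function bounded by $C_mL^{b+am}$.

$ii)$ For every $g\in C_c^\infty(J)$ and $D>0$, with $L=t^\gamma$,
\[
\int g(E)e^{itE}(\mu-\mu_L)(dE)=O(t^{-D}),\qquad t\to\infty.
\]
Then $\mu$ has a $C^\infty$ density on $J$.
\end{lemma}

\textbf{Proof}. The density of $\mu_L$ is the sum of a polynomial of degree less than $m$ and of a function whose derivatives up to order $m$ are $O(L^{b+am})$. By the bound on the mass, the coefficients of the polynomial are $O(L^{b+am})$ too. We integrate by parts $m$ times and use $ii)$:
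\[
\Big|\int g(E)e^{itE}\mu(dE)\Big|\leq Ct^{\gamma b-m(1-a\gamma)}+Ct^{-D}.
\]
Since $m$ and $D$ are arbitrary, the Fourier transform of $g\mu$ is rapidly decreasing. $\square$

\subsection{Main results}

We consider two classes of profiles.

\begin{itemize}
\item[$(M)$] $u:\R^d\to[0,\infty]$ is Borel, it is integrable outside some ball, and $u(\lambda x)\leq u(x)$ for every $x$ and every $\lambda\geq1$.

\item[$(I)$] $u\geq0$ is bounded, has compact support and is bounded below by a positive constant on some ball. Moreover there exists $R_0>0$ such that $u(x)=v(|x|)$ for $|x|>R_0$, where $v$ is not almost everywhere zero on $(R_0,\infty)$.
\end{itemize}

The class $(M)$ contains hard and soft convex obstacles, and the Gaussian, Yukawa and $|x|^{-\alpha}$ profiles, $\alpha>d$. No monotonicity is required in $(I)$, which contains every non zero continuous radial profile with compact support. It also contains $u+\varepsilon1_{B(0,R)}$ for every bounded $u\geq0$ with compact support in $B(0,R)$ and every $\varepsilon>0$.

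\begin{theorem}\label{ThAC}
Let $d\geq1$ and $\rho>0$.

\textbf{A.} If $(M)$ or $(I)$ holds, then $\nu$ is absolutely continuous on $\R$. We denote its density by $n$.

\textbf{B.} Suppose that $(M)$ holds, that $u$ has compact support and that $u$ is bounded below by a positive constant near the origin. Then for every compact interval $J\subset(0,\infty)$ there exist $c,C>0$ such that
\[
\int_J\exp\big(c\,n(E)^{1/d}\big)dE<\infty\qquad\mbox{and}\qquad\nu(Z)\leq C|Z|\ln^d\Big(2+\frac1{|Z|}\Big)
\]
for every Borel set $Z\subset J$.
\end{theorem}

For higher regularity we need a bound on the propagation. Given an open interval $J$ and $\beta>0$, we consider the following condition.

\begin{itemize}
\item[$(T_\beta)$] For every compact set $J'\subset J$ and every $D>0$ there exists $C$ such that
\[
\E\,\|1_{\{|x|\geq r\}}(H-E-i\eta)^{-1}\chi\|\leq Cr^{-D},\qquad E\in J',\quad r\geq1,\quad r^{-1/\beta}\leq\eta\leq1.
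\]
\end{itemize}

Since $1/\eta$ plays the role of time, $\beta$ is an upper bound for the transport exponent.

\begin{theorem}\label{ThCrit}
Let $u\in C_c^\infty(\R^d)$, $u\not\equiv0$, satisfy $(M)$. If $(T_\beta)$ holds on an open interval $J\subset(0,\infty)$ for some $\beta<2/d$, then $n\in C^\infty(J)$.
\end{theorem}

\begin{theorem}\label{ThSmooth}
Let $u\in C_c^\infty(\R^d)$, $u\not\equiv0$, satisfy $(M)$.

\textbf{A.} For every $d\geq1$ and $\rho>0$ there exists $E_0(\rho)>0$ such that $n\in C^\infty(-\infty,E_0(\rho))$. One may take $E_0(\rho)\to\infty$ as $\rho\to\infty$.

\textbf{B.} If $d=1$, then $n\in C^\infty(\R)$ for every $\rho>0$.
\end{theorem}

As a consequence, the Lifshitz tail passes to the density and to its derivatives.

\begin{corollary}
Let $u$ be as in Theorem \ref{ThSmooth}, and let $\gamma_d$ be the lowest Dirichlet eigenvalue of $-\Delta$ in the ball of unit volume. For every $j\geq0$,
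\[
\lim_{E\downarrow0}E^{d/2}\ln\sup_{[0,E]}|n^{(j)}|=-\rho\gamma_d^{d/2}.
\]
\end{corollary}

\textbf{Proof}. By \cite{DV} and \cite{Na}, $E^{d/2}\ln N(E)\to-\rho\gamma_d^{d/2}$. The function $N$ is smooth on $(-\infty,E_0)$ and vanishes on $(-\infty,0]$. Taylor's formula and the Landau--Kolmogorov inequality on $(-\infty,E]$ give, for $E\leq E_0/2$ and $m>j+1$,
\[
E^{-j-1}N(E)\leq\sup_{[0,E]}|n^{(j)}|\leq C_mN(E)^{1-(j+1)/m}.
\]
We let $E\to0$ and then $m\to\infty$. $\square$

\begin{remark}
By (\ref{CT1}), $(T_\beta)$ always holds for $\beta>1$. So in dimension two any sub-ballistic exponent implies smoothness, and in dimension three the threshold $2/3$ lies above the diffusive exponent $1/2$. We do not prove such bounds at high energies. Thus, for $d\geq2$, smoothness and even local boundedness of $n$ above $E_0$ remain open. We do not treat attractive profiles, nor repulsive ones which satisfy neither $(M)$ nor $(I)$.
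\end{remark}

\section{Existence of the density}\label{sect-ex}

In this section we fix $E_*>0$, and $f$ denotes a function in $C_c^\infty(-1,E_*)$ with $0\leq f\leq1$. We set $F(E)=\int_E^\infty f$. The following lemma is proved in Appendix \ref{app-ssf}.

\begin{lemma}\label{SSF}
Let $V,W\geq0$ be bounded functions on a cube, and let $h=-\Delta+V$ with Dirichlet conditions. For every $y\in\R^d$ and every integer $k\geq1$,
\[
0\leq\tr F(h)-\tr F(h+W)\leq k\|f\|_1+Ce^{E_*}\Big(e^{-ck^{1/d}}+\int_{|x-y|>k^{1/(2d)}}W(x)dx\Big),
\]
where $c$ and $C$ depend on $d$ only.
\end{lemma}

\subsection{Dilations}

Here $u\in C_c^\infty(\R^d)$ satisfies $(M)$ and is supported in $B(0,R)$. So $w(x):=-x\cdot\nabla u(x)\geq0$. For $s\in[0,1]$ we define, on $L^2(\Lambda_L)$ with Dirichlet conditions,
\[
K_s=-e^{-2s}\Delta+V_s,\qquad V_s(x)=\sum_{y\in\omega}u(e^s(x-y)).
\]
The change of variables $x\mapsto e^sx$ shows that
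\begin{equation}\label{unit}
K_s(\omega)\mbox{ is unitarily equivalent to }H_{e^sL}(e^s\omega).
\end{equation}
If $\omega$ has intensity $\rho$, then $e^s\omega$ has intensity $\rho e^{-ds}$. The family $K_s$ is decreasing:
\begin{equation}\label{As}
A_s:=-\partial_sK_s=-2e^{-2s}\Delta+\sum_{y\in\omega}w(e^s(\cdot-y))\geq-2e^{-2s}\Delta\geq cL^{-2}.
\end{equation}
At positive energies there is a lower bound which does not depend on $L$.

\begin{lemma}\label{Coer}
Suppose that $u\geq u_0>0$ on $\{|x|\leq r_0\}$, and let $J\subset(0,\infty)$ be compact. There exists $\kappa>0$, depending only on $d,u_0,r_0,R$ and $J$, such that
\begin{equation}\label{coer}
\kappa\|\psi\|^2\leq\<\psi,A_s\psi\>+\|(K_s-E)\psi\|^2
\end{equation}
for all $L$, all locally finite $\omega$, $s\in[0,1]$, $E\in J$ and $\psi$ in the domain of $K_s$.
\end{lemma}

\textbf{Proof}. By the change of variables in (\ref{unit}) we may take $s=0$. We extend $\psi$ by zero outside the box.

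\textbf{Step 1.} Let $\xi$ be a unit vector. For $r,r'\in[r_0,R]$,
\[
|\psi(r'\xi)|^2\leq2|\psi(r\xi)|^2+2R\int_{r_0}^R|\nabla\psi(t\xi)|^2dt.
\]
The positive measure $w(r\xi)dr/r$ on $[r_0,R]$ has mass $u(r_0\xi)\geq u_0$. We average in $r$ with respect to this measure, and then we integrate in $r'$ and $\xi$. This bounds the integral of $|\psi|^2$ over $\{r_0\leq|x|\leq R\}$. By Poincar\'e's inequality in the ball of radius $R'=R+\sqrt d+1$, and after a translation,
\begin{equation}\label{loc}
\int_{B(y,R')}|\psi|^2\leq C\int w(x-y)|\psi|^2dx+C\int_{B(y,R')}|\nabla\psi|^2.
\end{equation}
We select one point of $\omega$ in each cube of the unit lattice which contains some. The corresponding balls $B(y,R')$ have bounded overlap and they cover $S=\{x:\dist(x,\omega)\leq R+1\}$. Summing (\ref{loc}), we get $\|1_S\psi\|^2\leq C\<\psi,A_0\psi\>$.

\textbf{Step 2.} Let $\theta(x)=1\wedge(\dist(x,\omega)-R)^+$. Then $\theta V_0=0$, $|\nabla\theta|\leq1_S$, and $\theta=1$ outside $S$. Taking the scalar product of $(K_0-E)\psi$ with $\theta^2\psi$ gives
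\[
E\|\theta\psi\|^2\leq2\|\nabla\psi\|^2+\|1_S\psi\|^2+\|\theta\psi\|\,\|(K_0-E)\psi\|.
\]
Since $\|\psi\|^2\leq\|\theta\psi\|^2+\|1_S\psi\|^2$, the result follows from Step 1. $\square$

\subsection{Monotone profiles}

\textbf{Proof of Theorem \ref{ThAC} under $(M)$.} In the first two steps $u\in C_c^\infty(\R^d)$. We set
\[
\phi_L(s)=L^{-d}\,\E_\rho\tr F(K_s),\qquad\varepsilon_k=e^{-ck^{1/d}}+\int_{|x|>k^{1/(2d)}}u.
\]
By (\ref{dos}) and (\ref{unit}), $\phi_L(s)\to\phi(s):=e^{ds}\nu_{\rho e^{-ds}}(F)$ as $L\to\infty$.

\textbf{Step 1.} We bound $\phi(s)-\phi(0)$ from above. The variable $\tr F(H_L)$ is bounded and depends only on the points in $\Lambda_{L+2R}$. So the perturbation formula for Poisson processes (\cite{LP}, Chapter 19) gives
\[
-\frac d{d\rho}\E_\rho\tr F(H_L)=\int_{\Lambda_{L+2R}}\E_\rho\big(\tr F(H_L(\omega))-\tr F(H_L(\omega\cup\{y\}))\big)dy.
\]
We apply Lemma \ref{SSF}, integrate over the intensity, divide by $L^d$ and let $L\to\infty$. For $\rho'<\rho$ we get
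\[
\nu_{\rho'}(F)-\nu_\rho(F)\leq C(\rho-\rho')(k\|f\|_1+\varepsilon_k).
\]
By (\ref{Laplace}), $N(E)\leq e^E$ for every intensity. Hence $\nu_{\rho'}(F)\leq C\|f\|_1$, and
\begin{equation}\label{up}
\phi(s)-\phi(0)\leq Cs(k\|f\|_1+\varepsilon_k),\qquad C=C(d,\rho,E_*).
\end{equation}

\textbf{Step 2.} For the lower bound we use $\partial_s\tr F(K_s)=\tr(A_sf(K_s))$. The $j$-th Dirichlet eigenvalue of $-\Delta$ in $\Lambda_L$ is at least $cj^{2/d}L^{-2}$, and $0\leq f(K_s)\leq1$. Computing the trace in the eigenbasis of $-\Delta$, we obtain from (\ref{As})
\begin{equation}\label{low}
L^{-d}\tr(A_sf(K_s))\geq c\big(L^{-d}\tr f(K_s)\big)^p
\end{equation}
with $p=1+2/d$ and $c=c(d)$. Under the hypotheses of part \textbf{B}, and for $f$ supported in a fixed compact subset of $(0,\infty)$, Lemma \ref{Coer} applied to the eigenfunctions gives (\ref{low}) with $p=1$ and $c=\kappa$. In both cases Jensen's inequality and Fatou's lemma yield
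\[
\phi(s)-\phi(0)\geq c\int_0^s\nu_{\rho e^{-ds'}}(f)^p\,ds'.
\]
By (\ref{Laplace}), $\nu_\rho(f)$ is continuous in $\rho$. We compare with (\ref{up}) and let $s\to0$:
\begin{equation}\label{key}
\nu(f)^p\leq C(k\|f\|_1+\varepsilon_k).
\end{equation}

\textbf{Step 3.} We remove the smoothness assumption. Let $u$ be bounded, compactly supported and satisfy $(M)$. Let $\bar u(x)$ be the average of $u(gx)$ with respect to a smooth probability density on the matrices $g$ close to the identity. Then $\bar u$ satisfies $(M)$ and is smooth away from the origin. Let $\zeta$ be a smooth, radially non increasing cut-off, equal to $1$ near the origin and supported in a small ball. The function
\[
\tilde u=\|u\|_\infty-(\|u\|_\infty-\bar u)(1-\zeta)
\]
belongs to $C_c^\infty(\R^d)$, satisfies $(M)$ and can be taken arbitrarily close to $u$ in $L^1$. Moreover $\int_{|x|>r}\tilde u\leq2\int_{|x|>r/2}u$ for $r\geq1$. In case \textbf{B} the parameters $u_0,r_0,R$ are replaced by $u_0,r_0/2,2R$.

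By (\ref{Laplace}), convergence of the profiles in $L^1$ implies vague convergence of the measures. So (\ref{key}) holds for $u$, with $k^{1/(2d)}/2$ in place of $k^{1/(2d)}$ in $\varepsilon_k$. The constant does not depend on $\|u\|_\infty$, and in case \textbf{A} it does not depend on $u$ at all. Hence the inequality passes to the limit along $(u\wedge j)1_{B(0,j)}$, for any $u$ satisfying $(M)$. We have $\varepsilon_k\to0$, and $\varepsilon_k=e^{-ck^{1/d}}$ for large $k$ if $u$ has compact support. Lemma \ref{Bal1} concludes the proof. $\square$

\subsection{Isotropic profiles}

Under $(I)$ the dilation is no longer monotone, and we replace it by a local motion. In a region where the potential is high, the square of an eigenfunction is subharmonic. We show that the energy increases when $2d$ impurities placed in such a region move away from each other.

Let $R>R_0$ be the essential supremum of $\{r>R_0:v(r)>0\}$. Let $e_1,\dots,e_{2d}$ be the coordinate vectors and their opposites. We set $\mathbf e=(e_1,\dots,e_{2d})$ and $\mathbf y^0=\frac R{10d}\,\mathbf e$.

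\begin{lemma}\label{Trap}
There exist an open neighbourhood $\mathcal Y$ of $\mathbf y^0$, a ball $B$ and $m>0$ with the following property. Let $\psi\in H^2(B(0,2R))$ be real and satisfy $\Delta\psi=q\psi$ with $q\geq m$. Then for $\mathbf y=(y_i)_i\in\mathcal Y$,
\begin{equation}\label{force}
\sum_{i=1}^{2d}\int u(x-y_i)\,e_i\cdot\nabla(\psi^2)(x)\,dx\geq\int_B\psi^2.
\end{equation}
\end{lemma}

\textbf{Proof}. \textbf{Step 1.} We put $c_i(z)=e_i\cdot z/|z|$ and
\[
\mathcal C_i=\Big\{z:|z|>R_0,\ c_i(z)>\frac1{2\sqrt d}\Big\},\qquad O=\bigcup_iB(y_i^0,R).
\]
Suppose that $x\notin O$ and $|x-y_i^0|=R$. Then $y_i^0$ is a closest centre to $x$, so $e_i\cdot x=|x|_\infty\geq0.9R/\sqrt d$. It follows that $x-y_i^0\in\mathcal C_i$. Hence the compact sets $y_i^0+(\overline B(0,R)\setminus\mathcal C_i)$ are contained in $O$. So we may choose a compact set $\mathcal K\subset O$ and $\mathcal Y$ such that, for every $i$,
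\begin{equation}\label{cover}
\mathbf y\in\mathcal Y,\ x\notin\mathcal K\quad\Longrightarrow\quad|x-y_i|>R\ \mbox{ or }\ x-y_i\in\mathcal C_i.
\end{equation}

\textbf{Step 2.} Let $U(r)=\int_{r\vee R_0}^\infty v$. This function is Lipschitz, positive for $r<R$ and null for $r\geq R$. Let $g_i$ be a smooth, strictly positive function on $\R^d$ which equals $c_i$ on $\mathcal C_i$. We define
\[
h(x)=\sum_iU(|x-y_i|)g_i(x-y_i),\qquad X(x)=\sum_iu(x-y_i)e_i+\nabla h(x).
\]
Both are bounded and, for $\mathcal Y$ small, have compact support in $B(0,2R)$. Write $z=x-y_i$ and $r=|z|$. The $i$-th term of $X$ vanishes for $r>R$. For $z\in\mathcal C_i$ it equals
\[
v(r)\Big(e_i-c_i\frac zr\Big)+U(r)\nabla c_i=(rv(r)+U(r))\nabla c_i.
\]
Since $\nabla c_i$ is tangent to the spheres, the distributional divergence of this field is
\[
(rv+U)\Delta c_i=-(d-1)(rv+U)\,c_i/r^2\leq0.
\]
By (\ref{cover}), $\mathrm{div}\,X\leq0$ outside $\mathcal K$.

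\textbf{Step 3.} Let $\zeta\in C_c^\infty(O)$ satisfy $0\leq\zeta\leq1$ and $\zeta=1$ near $\mathcal K$, and let $S=\supp\zeta$. We shrink $\mathcal Y$ so that $h\geq c>0$ on $S$. The left hand side of (\ref{force}) equals
\[
\int X\cdot\nabla((1-\zeta)\psi^2)+\int X\cdot\nabla(\zeta\psi^2)+\int h\,\Delta(\psi^2).
\]
The first term is non negative by Step 2. The second is at least $-C\int_S(\psi^2+|\psi||\nabla\psi|)$. Since $\Delta(\psi^2)=2|\nabla\psi|^2+2q\psi^2$, the third is at least $2c\int_S(|\nabla\psi|^2+m\psi^2)$. For large $m$ the sum is at least $\int_S\psi^2$, and we take $B\subset S$. $\square$

\medskip

\textbf{Proof of Theorem \ref{ThAC} under $(I)$.} Let $\Omega_0$ be the event that $V_\omega\geq E_*+m$ on $B(0,2R)$. It has positive probability, because $u$ is bounded below on a ball. We fix $\omega\in\Omega_0$. We denote by $H^{\mathbf y}$ the operator associated with $\omega\cup\{y_1,\dots,y_{2d}\}$, by $V^{\mathbf y}$ its potential, and by $\lambda_j(\mathbf y)$ the eigenvalues of $H_L^{\mathbf y}$, where $L>4R$.

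\textbf{Step 1.} We have
\[
|\<\psi,(V^{\mathbf y}-V^{\mathbf y'})\psi\>|\leq C|\mathbf y-\mathbf y'|\,\|\psi\|\,\|\nabla\psi\|,
\]
so the $\lambda_j$ are Lipschitz. Let $\mathbf y$ be a point where all of them are differentiable. Let $(\psi_{j,s})_j$ be a real orthonormal eigenbasis of $H_L^{\mathbf y+s\mathbf e}$. For each $j$ these functions are bounded in $H^2$. Along a sequence $s\to0$ they converge in $H^1$ to orthonormal eigenfunctions $\psi_j$ of $H_L^{\mathbf y}$. We divide the identity
\[
(\lambda_j(\mathbf y+s\mathbf e)-\lambda_j(\mathbf y))\<\psi_{j,s},\psi_j\>=\int(V^{\mathbf y+s\mathbf e}-V^{\mathbf y})\psi_{j,s}\psi_j
\]
by $s$, and we use that $\psi_{j,s}\psi_j\to\psi_j^2$ in $W^{1,1}$. We find that $\partial_{\mathbf e}\lambda_j$ is the left hand side of (\ref{force}) with $\psi=\psi_j$. Lemma \ref{Trap} applies whenever $\lambda_j\leq E_*$. Therefore
\[
\tr(1_Bf(H_L^{\mathbf y})1_B)\leq-\partial_{\mathbf e}\tr F(H_L^{\mathbf y})\qquad\mbox{for almost every }\mathbf y\in\mathcal Y.
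\]

\textbf{Step 2.} Let $0\leq\theta\in C_c^\infty(\mathcal Y)$. We integrate by parts and use Lemma \ref{SSF}. For large $k$,
\begin{align*}
\int\theta(\mathbf y)\tr(1_Bf(H_L^{\mathbf y})1_B)d\mathbf y&\leq\int\partial_{\mathbf e}\theta(\mathbf y)\big(\tr F(H_L^{\mathbf y})-\tr F(H_L(\omega))\big)d\mathbf y\\
&\leq C\big(k\|f\|_1+e^{-ck^{1/d}}\big).
\end{align*}
Since $C_c^\infty(\R^d)$ is a core for $H^{\mathbf y}$, $f(H_L^{\mathbf y})\to f(H^{\mathbf y})$ strongly as $L\to\infty$. By Fatou's lemma the same bound holds for $H^{\mathbf y}$. Let $Z\subset(-1,E_*)$ be a Borel set of measure zero. Lemma \ref{Bal1} shows that $1_B1_Z(H^{\mathbf y})=0$ for almost every $\mathbf y\in\mathcal Y$.

\textbf{Step 3.} Take such a $\mathbf y$, and let $\psi$ be in the range of $1_Z(H^{\mathbf y})$. The function $\Phi(t,\cdot)=\cosh(t\sqrt{H^{\mathbf y}})\psi$ stays in this range, so it vanishes on $\R\times B$. It solves $\Delta_{t,x}\Phi=V^{\mathbf y}\Phi$, and the potential is locally bounded. By unique continuation $\Phi=0$. Hence $1_Z(H^{\mathbf y})=0$.

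If $\mathbf y$ is uniform in $\mathcal Y$ and independent of $\omega$, the law of $\omega\cup\{y_1,\dots,y_{2d}\}$ is absolutely continuous with respect to the law of $\omega$. So the event $\{1_Z(H)=0\}$ has positive probability. It is translation invariant, hence it has probability one by ergodicity. By (\ref{dos}), $\nu(Z)=0$. $\square$

\section{Smoothness of the density}\label{sect-smooth}

From now on $u\in C_c^\infty(\R^d)$ satisfies $(M)$, is supported in $B(0,R)$ and is not identically zero. Then $u(0)>0$, so Lemma \ref{Coer} applies.

\subsection{The approximating measures and their blow up}

We fix a probability density $\vartheta\in C_c^\infty(0,1)$. For large $L$ we set $\delta=L^{-d/2}$ and
\begin{equation}\label{nuL}
\nu_L(f)=\int\delta^{-1}\vartheta(s/\delta)\,e^{-ds}\,\E\tr\big(1_{\Lambda_{e^s}}f(H_{e^sL})\big)\,ds.
\end{equation}
By the heat kernel bound, the mass of $\nu_L$ on a bounded interval is bounded uniformly in $L$.

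The operator $K_s$ depends only on the points in $\Lambda_{2L}$. Let $\mathcal N$ be their number and $\bar{\mathcal N}=\rho(2L)^d$. On $\Lambda_{2L}$, the Poisson law of intensity $\rho e^{ds}$ has the density
\[
\mathcal E(s)=\exp\big(ds(\mathcal N-\bar{\mathcal N})-\bar{\mathcal N}(e^{ds}-1-ds)\big)
\]
with respect to the one of intensity $\rho$. So (\ref{unit}) gives
\begin{equation}\label{rep}
\nu_L(f)=\E\int\Psi(s)\tr(\chi f(K_s))\,ds,\qquad\Psi(s)=\delta^{-1}\vartheta(s/\delta)e^{-ds}\mathcal E(s).
\end{equation}
Let $Y=\exp(2d\delta|\mathcal N-\bar{\mathcal N}|)$ and $M=1+\sup_{x\in\Lambda_L}\#(\omega\cap B(x,R))$. Since $\bar{\mathcal N}\delta^2=2^d\rho$, for $s\in[0,\delta]$ and all $j\geq0$, $p\geq1$ we have
\begin{equation}\label{mom}
|\Psi^{(j)}(s)|\leq C_jY\delta^{-1-j},\quad\|\partial_s^jV_s\|_\infty\leq C_jM,\quad\E Y^p\leq C_p,\quad\E M^p\leq C_p\ln^pL.
\end{equation}

\begin{proposition}\label{Blow}
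Let $J$ be a bounded open interval. Put $a=d/2$ if $\bar J\subset(0,\infty)$, and $a=4+d/2$ otherwise. For every $m\geq d$, the distribution $\nu_L^{(m-1)}$ coincides on $J$ with a function bounded by $C_mL^{d+1+am}$.
\end{proposition}

\textbf{Proof}. Inequality (\ref{coer}) holds for $E\in J$, with a constant $\kappa\leq1$ in the first case and, by (\ref{As}), with $\kappa=cL^{-2}$ in the second. In both cases $(\kappa^2\delta)^{-1}\leq CL^a$. We fix $z=E-i\eta$ with $E\in J$ and $0<\eta\leq1$. We will prove that
\begin{equation}\label{Stiel}
\Big|\int(\lambda-z)^{-m}\nu_L(d\lambda)\Big|\leq C_mL^{d+1}(\kappa^2\delta)^{-m}.
\end{equation}
As $\eta\to0$, the imaginary part of this integral converges in the sense of distributions to a non zero multiple of $\nu_L^{(m-1)}$. So (\ref{Stiel}) implies the statement.

\textbf{Step 1.} We integrate by parts in (\ref{rep}) by moving $s$ into the complex plane. Let $q=m+1$. For $\sigma\geq0$ we define
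\[
\tilde K=-e^{-2(s-i\sigma)}\Delta+\sum_{j=0}^q\frac{(-i\sigma)^j}{j!}\partial_s^jV_s,\qquad\tilde\Psi=\sum_{j=0}^q\frac{(-i\sigma)^j}{j!}\Psi^{(j)}(s).
\]
With $\bar\partial=\partial_\sigma+i\partial_s$ and $\sigma\leq\delta$, (\ref{mom}) gives
\begin{equation}\label{dbar}
\|\bar\partial\tilde K\|\leq CM\sigma^q,\qquad\int|\tilde\Psi|ds\leq CY,\qquad\int|\bar\partial\tilde\Psi|ds\leq CY\sigma^q\delta^{-q-1}.
\end{equation}
We set $\sigma_0=c\kappa\delta/M$ with $c$ small. We claim that $G=(\tilde K-z)^{-1}$ exists and
\begin{equation}\label{G}
\|G\|\leq\frac8{\kappa\sigma},\qquad0<\sigma\leq\sigma_0.
\end{equation}
Let $\|\psi\|=1$ and $\varphi=(\tilde K-z)\psi$. Both terms of $A_s$ are non negative, so $\mathrm{Im}\,\tilde K\geq\frac\sigma2A_s-CM\sigma^3$. Hence
\[
\frac\sigma2\<\psi,A_s\psi\>+\eta\leq\|\varphi\|+CM\sigma^3.
\]
The operator $e^{-2i\sigma}(\tilde K-z)-(K_s-E)$ is bounded, with norm at most $CM\sigma+\eta$. It follows that $\|(K_s-E)\psi\|\leq2\|\varphi\|+CM\sigma$. Then (\ref{coer}) gives
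\[
\kappa\leq\frac2\sigma\|\varphi\|+8\|\varphi\|^2+CM^2\sigma^2.
\]
The last term is at most $\kappa/2$, so $\|\varphi\|\geq\kappa\sigma/8$. The operator $\tilde K$ has compact resolvent, so injectivity of $\tilde K-z$ implies invertibility. This proves (\ref{G}).

\textbf{Step 2.} From (\ref{G}) and the definition of $\tilde K$ we get $\|(1-\Delta)G\|\leq CM/(\kappa\sigma)$. Moreover $\tr(1-\Delta)^{-d}\leq CL^d$. So the Schatten norm of order $m\geq d$ satisfies
\begin{equation}\label{Sch}
\|G\|_{\mathcal S_m}^m\leq\|G\|_{\mathcal S_d}^d\|G\|^{m-d}\leq C(ML)^d(\kappa\sigma)^{-m}.
\end{equation}
Let $I(\sigma)=\int\tilde\Psi\tr(\chi G^m)ds$. This function is continuous at $\sigma=0$ because $\eta>0$. By (\ref{rep}), $\E I(0)$ is the integral in (\ref{Stiel}). Since $\tilde\Psi$ has compact support in $s$, we have $I'(\sigma)=\int\bar\partial\big(\tilde\Psi\tr(\chi G^m)\big)ds$. Also $\bar\partial G=-G(\bar\partial\tilde K)G$. Therefore (\ref{dbar}), (\ref{G}) and (\ref{Sch}) give
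\begin{align*}
|I(\sigma_0)|&\leq CY(ML)^d(\kappa\sigma_0)^{-m},\\
|I'(\sigma)|&\leq CY(ML)^d(\kappa\sigma)^{-m}\Big(\frac{\sigma^q}{\delta^{q+1}}+\frac{M\sigma^{q-1}}\kappa\Big).
\end{align*}
We integrate over $[0,\sigma_0]$. Since $q=m+1$, $\sigma_0\leq\delta$ and $M\sigma_0\leq\kappa$, we obtain
\[
|I(0)|\leq CY(ML)^d(\kappa\sigma_0)^{-m}\leq CYM^{d+m}L^d(\kappa^2\delta)^{-m}.
\]
Taking expectations and using (\ref{mom}) proves (\ref{Stiel}). $\square$

\subsection{The speed of convergence}

\begin{proposition}\label{Speed}
Suppose that $(T_\beta)$ holds on $J$, and let $\gamma>\beta$. Let $g\in C_c^\infty(J)$, $f(E)=g(E)e^{itE}$ and $L=t^\gamma$. Then $\nu(f)-\nu_L(f)=O(t^{-D})$ for every $D$, as $t\to\infty$.
\end{proposition}

\textbf{Proof}. \textbf{Step 1.} By stationarity, (\ref{nuL}) becomes $\nu(f)$ if $H_{e^sL}$ is replaced by $H$. So it suffices to estimate the expectation of
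\[
\Xi=\big|\tr\big(\chi'(f(H)-f(H_{L'}))\chi'\big)\big|,
\]
uniformly for $L'\in[L,2L]$ and for indicator functions $\chi'$ of cubes contained in $\Lambda_2$. Let $f_1(E)=e^{2E}f(E)$, so that $f(H)=e^{-H}f_1(H)e^{-H}$. By the Feynman--Kac formula, $e^{-H_{L/2}}\chi'$ has bounded Hilbert--Schmidt norm. In this norm it differs by at most $Ce^{-cL^2}$ from $e^{-H}\chi'$ and from $e^{-H_{L'}}\chi'$. With $\chi_L=1_{\Lambda_{L/2}}$, we get
\[
\Xi\leq Ce^{-cL^2}+C\|\chi_L(f_1(H)-f_1(H_{L'}))\chi_L\|.
\]

\textbf{Step 2.} For $z=E+i\eta$ we set
\[
\mathcal R(z)=\chi_L\big((H-z)^{-1}-(H_{L'}-z)^{-1}\big)\chi_L.
\]
Let $\theta$ be a cut-off equal to $1$ on $\Lambda_{L-4}$ and supported in $\Lambda_{L-2}$. Then
\[
\mathcal R(z)=\chi_L(H_{L'}-z)^{-1}[-\Delta,\theta](H-z)^{-1}\chi_L.
\]
We use (\ref{Cacc}), cover $\Lambda_{L/2}$ by unit cubes and use stationarity. This gives
\[
\E\|\mathcal R(z)\|\leq C|\eta|^{-1}L^d\,\E\|1_{\{|x|\geq L/5\}}(H-z)^{-1}\chi\|.
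\]
By $(T_\beta)$ and complex conjugation, this is smaller than any power of $1/t$ when $E\in\supp g$ and $\eta_0\leq|\eta|\leq1$, where $\eta_0=(L/5)^{-1/\beta}$.

\textbf{Step 3.} For every $q\geq1$, the function $f_1$ has an almost analytic extension $\tilde f_1$ which is supported in $\supp g\times[-1/t,1/t]$ and satisfies $|\partial_{\bar z}\tilde f_1|\leq C_qt(t|\eta|)^q$. It is the Taylor polynomial of order $q$ multiplied by a cut-off in $t\eta$. By the Helffer--Sj\"ostrand formula,
\[
\E\|\chi_L(f_1(H)-f_1(H_{L'}))\chi_L\|\leq\frac1\pi\iint|\partial_{\bar z}\tilde f_1|\;\E\|\mathcal R(z)\|\,dE\,d\eta.
\]
The region $|\eta|\geq\eta_0$ is negligible by Step 2. In the remaining region we use $\|\mathcal R(z)\|\leq2/|\eta|$. Its contribution is at most $C(t\eta_0)^q\leq Ct^{-q(\gamma/\beta-1)}$, and $q$ is arbitrary. $\square$

\subsection{The balance}

\textbf{Proof of Theorem \ref{ThCrit}.} We choose $\gamma\in(\beta,2/d)$. Consider a bounded open interval whose closure is contained in $J$. On this interval Propositions \ref{Blow} and \ref{Speed} give the hypotheses of Lemma \ref{Bal2}, with $a=d/2$ and $b=d+1+a$. $\square$

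\medskip

At the bottom of the spectrum we need the following estimate, which is proved in Appendix \ref{app-msa}. The localization theorem of \cite{GHK} is an almost sure statement, whereas we need rapid decay in expectation.

\begin{proposition}\label{MSA}
For every $\rho>0$ there exist $E_0(\rho),c,C>0$ such that
\[
\E\|1_{\{|x|\geq r\}}(H-E-i\eta)^{-1}\chi\|\leq C\eta^{-1}e^{-r^c}
\]
for $E\in[-1,E_0(\rho)]$, $0<\eta\leq1$ and $r\geq1$. One may take $E_0(\rho)\to\infty$ as $\rho\to\infty$.
\end{proposition}

\textbf{Proof of Theorem \ref{ThSmooth}.} \textbf{A.} By Proposition \ref{MSA}, $(T_\beta)$ holds on $J=(-1,E_0)$ for every $\beta>0$. We take $a=4+d/2$ and $\beta<\gamma<1/a$, and we apply Lemma \ref{Bal2} with Propositions \ref{Blow} and \ref{Speed}. On $(-\infty,0)$ the density is zero.

\textbf{B.} By (\ref{CT1}), $(T_{3/2})$ holds on $\R$. For $d=1$ Theorem \ref{ThCrit} then gives $n\in C^\infty(0,\infty)$. A neighbourhood of the origin is covered by part \textbf{A}. $\square$

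\appendix

\section{A spectral shift estimate}\label{app-ssf}

We prove Lemma \ref{SSF}. The singular value estimate in Step 2 is due to Hundertmark, Killip, Nakamura, Stollmann and Veseli\'c \cite{HKNSV}.

\textbf{Step 1.} Let $h_1\leq h_2$ be Schr\"odinger operators on the cube with bounded non negative potentials. Let $\xi\geq0$ be the difference of their eigenvalue counting functions. Then
\[
\tr F(h_1)-\tr F(h_2)=\int f\xi,\qquad\int e^{-E}\xi(E)dE=\tr(e^{-h_1}-e^{-h_2}).
\]
By Duhamel's formula and the heat kernel bound, the last trace is at most $(4\pi)^{-d/2}$ times the $L^1$ norm of the difference of the potentials. So the part of $W$ outside $B(y,k^{1/(2d)})$ contributes at most $e^{E_*}$ times its integral. We may therefore assume that $W$ vanishes outside this ball.

\textbf{Step 2.} Let $D=e^{-h}-e^{-h-W}$. Take $j\geq k$ and $r=2j^{1/(2d)}$. Let $D_r$ be the same difference for the Dirichlet restrictions to the intersection of the cube with $B(y,r)$.

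In the Feynman--Kac representation of $D-D_r$, only paths which visit $\supp W$ and do not stay in $B(y,r)$ contribute, and their weight is in $[0,1]$. Such paths have diameter at least $r/2$. Schur's test gives $\|D-D_r\|\leq Ce^{-cr^2}$.

The $l$-th eigenvalue of each restricted operator is at least $cl^{2/d}r^{-2}$. So the $j$-th singular value of $D_r$ is at most $2\exp(-cj^{2/d}r^{-2})$. Altogether, the singular values of $D$ satisfy
\[
s_j(D)\leq Ce^{-cj^{1/d}},\qquad j\geq k.
\]
Hence $D=D'+D''$, where both operators are self-adjoint, $D''$ has rank at most $k$, and $\tr|D'|\leq Ce^{-ck^{1/d}}$.

\textbf{Step 3.} For a compact self-adjoint operator $A$ and $\tau>0$, let $\#(\tau,A)$ be the number of its eigenvalues in $[\tau,\infty)$. We put $A=e^{-h-W}$ and
\[
\xi_1(\tau)=\#(\tau,A+|D'|)-\#(\tau,A)\geq0.
\]
Then $\int_0^\infty\xi_1=\tr|D'|$. Since $e^{-h}\leq A+|D'|+D''$, the min-max principle gives $\xi(E)\leq k+\xi_1(e^{-E})$. We conclude that
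\[
\int f\xi\leq k\|f\|_1+e^{E_*}\tr|D'|.\qquad\square
\]

\section{Multiscale analysis at fixed energy}\label{app-msa}

We prove Proposition \ref{MSA}. The scheme is that of \cite{Sp} and \cite{GK1}. The new point is that the Wegner estimate comes from choosing the side of the box. We fix $E_*\geq1$ and $z=E+i\eta$ with $E\in[-1,E_*]$ and $0<\eta\leq1$. All the cubes have side at least $100+2R$. In Steps 1 and 2 the constants depend only on $d$ and $E_*$.

\textbf{Step 1.} For every $L$ and $\varepsilon\leq1$ there exists a deterministic $L'\in[L,2L]$ such that
\begin{equation}\label{Weg}
\P\big(\|(H_{L'}-z)^{-1}\|>1/\varepsilon\big)\leq C(1+\rho)L^{2d+2}\varepsilon.
\end{equation}
Indeed, let $Z=[E-\varepsilon,E+\varepsilon]$ and $\delta'=\frac12(1+\rho)^{-1/2}L^{-d/2}$. As in (\ref{rep}),
\[
\int_0^{\delta'}\E\tr1_Z(H_{e^sL})\,ds=\E\int_0^{\delta'}\mathcal E(s)\tr1_Z(K_s)\,ds,
\]
and $\E\sup_{s\leq\delta'}\mathcal E(s)\leq C$. At most $CL^d$ eigenvalues of $K_s$ ever visit $Z$. By (\ref{As}), each of them decreases with speed at least $cL^{-2}$. So the right hand side is at most $CL^{d+2}\varepsilon$, and (\ref{Weg}) holds for some $L'=e^sL$.

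\textbf{Step 2.} For $Q=x+\Lambda_\ell$ we put $Q^{\rm in}=x+\Lambda_{\ell/3}$, $Q^{\rm out}=Q\setminus(x+\Lambda_{\ell-4})$ and
\[
\Gamma(Q)=\|1_{Q^{\rm out}}(H_Q-z)^{-1}1_{Q^{\rm in}}\|.
\]
The resolvent kernel is symmetric, so the two indicators may be exchanged. Using a cut-off and (\ref{Cacc}), we see that
\begin{equation}\label{SL}
(H-z)\varphi=0\mbox{ in }Q\quad\Longrightarrow\quad\|1_{Q^{\rm in}}\varphi\|\leq C\,\Gamma(Q)\|1_Q\varphi\|.
\end{equation}

Let $\ell$ and a small $\varepsilon$ be given. We call a cube $Q$ of side $\ell$ bad if $\Gamma(Q)>\varepsilon$, and we denote by $p$ the probability of this event. By Step 1 we choose $L\in[200\ell,400\ell]$ for which (\ref{Weg}) holds.

We consider the cubes of side $\ell$ contained in $\Lambda_L$ and centred in $(\ell/3)\mathbb Z^d$. Their number is bounded. Two of them are independent if their centres are at distance at least $2\ell$ in the norm $|\cdot|_\infty$. So, outside an event of probability $Cp^2+C(1+\rho)\ell^{2d+2}\varepsilon$, we have $\|(H_L-z)^{-1}\|\leq1/\varepsilon$, and the centres of the bad cubes are within $2\ell$ of each other. In that case there exists $r\in\{L/4,3L/8\}$ such that, with
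\[
S_j=\{x:\big||x|_\infty-r\big|\leq j\ell\},
\]
no bad cube is centred in $S_{10}$.

Let $\varphi=(H_L-z)^{-1}\psi$, where $\psi$ is a unit vector supported in $\Lambda_{L/3}$. For $1\leq j\leq5$ we cover $S_j$, up to a null set, by inner cubes $Q^{\rm in}$. The corresponding cubes $Q$ are not bad, have bounded overlap, and lie in $S_{j+1}$, which is disjoint from $\Lambda_{L/3}$. By (\ref{SL}), $\|1_{S_j}\varphi\|\leq C\varepsilon\|1_{S_{j+1}}\varphi\|$. Since $\|\varphi\|\leq1/\varepsilon$, we get $\|1_{S_1}\varphi\|\leq C\varepsilon^4$.

Let $\theta$ be a cut-off equal to $0$ for $|x|_\infty\leq r$ and to $1$ for $|x|_\infty\geq r+1$. Then $\theta\varphi=(H_L-z)^{-1}[-\Delta,\theta]\varphi$. By (\ref{Cacc}), $\|\theta\varphi\|\leq C\varepsilon^3$. So $\Gamma(\Lambda_L)\leq\varepsilon^2$ if $\varepsilon$ is small enough.

We iterate this construction, starting from $\ell_0$ and $\varepsilon_0$. We obtain scales $\ell_{k+1}\in[200\ell_k,400\ell_k]$, and we set
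\[
\varepsilon_k=\varepsilon_0^{2^k},\qquad p_k=\P(\Gamma(\Lambda_{\ell_k})>\varepsilon_k),\qquad q_k=(1+\rho)\ell_k^{2d+2}\varepsilon_k.
\]
Then $p_{k+1}\leq C(p_k^2+q_k)$ and $q_{k+1}\leq Cq_k^2$. So $x_k=p_k+\sqrt{q_k}$ satisfies $x_{k+1}\leq Cx_k^2$. Consequently there exists $c_*=c_*(d,E_*)>0$ such that
\begin{equation}\label{start}
x_0\leq c_*\quad\Longrightarrow\quad x_k\leq2^{-2^k}\mbox{ for every }k.
\end{equation}

\textbf{Step 3.} We check that $x_0\leq c_*$. First let $\rho$ be fixed and $E_*=1$. We divide $\Lambda_{\ell_0}$ into cubes $Q$ of side $b\in[\ln^2\ell_0,2\ln^2\ell_0]$. With probability tending to one as $\ell_0\to\infty$, each of them contains a point of $\omega$ in its concentric cube of side $b/2$. Then it contains a ball $B$ of fixed radius on which $V_\omega\geq u(0)/2$. By Poincar\'e's inequality,
\[
\int_Q|\psi|^2\leq Cb^d\Big(\int_B|\psi|^2+b^2\int_Q|\nabla\psi|^2\Big).
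\]
Summing over the cubes gives $H_{\ell_0}\geq cb^{-d-2}=:2E_0$. On this event, and for $E\leq E_0$, (\ref{CT2}) gives $\Gamma(\Lambda_{\ell_0})\leq\varepsilon_0:=\ell_0^{-2d-3}$ if $\ell_0$ is large. Thus $x_0\leq c_*$ for a suitable $\ell_0$, uniformly in $E\in[-1,E_0]$ and in $\eta$.

Now let $E_*$ and $\ell_0$ be fixed, and let $\rho\to\infty$. With probability tending to one, $V_\omega\geq c\rho$ on $\Lambda_{\ell_0}$. Then (\ref{CT2}) gives $\Gamma(\Lambda_{\ell_0})\leq\varepsilon_0:=\rho^{-2}$ for all $E\leq E_*$. So, for large $\rho$, we have $x_0\leq c_*$ and we may take $E_0=E_*$.

\textbf{Step 4.} Given a large $r$, let $k$ be the largest integer such that $\sqrt d\,\ell_k\leq r$. We apply (\ref{SL}) in $\Lambda_{\ell_k}$ to $\varphi=(H-z)^{-1}\psi$, with $\psi$ supported in $\{|x|\geq r\}$. By the symmetry of the kernel and the bound $\|(H-z)^{-1}\|\leq1/\eta$,
\[
\E\|1_{\{|x|\geq r\}}(H-z)^{-1}\chi\|\leq\eta^{-1}(C\varepsilon_k+p_k).
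\]
Since $r<\sqrt d\,400^{k+1}\ell_0$, we have $2^k\geq cr^{1/9}$, uniformly in $z$. The conclusion follows from (\ref{start}). $\square$

\end{document}
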